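\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Primes with restricted digits in number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an integral basis of a number field, and forbid one decimal digit in each coordinate. We prove an asymptotic formula for the number of primes which remain. For example, infinitely many primes have the form $x^2+y^2$ where neither $x$ nor $y$ contains the digit $7$.

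The main step is a `Type II' estimate for all factors between the cube root and its square. For most frequencies we discard the leading digits by Cauchy--Schwarz. The other frequencies are close to fractions of low height, and we use Roth's theorem over number fields to show that their first and last digits behave independently.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field of degree $d$, and let $\omega_1,\dots,\omega_d$ be a $\mathbb{Z}$-basis of its ring of integers $\OO$. Fix $a_1,\dots,a_d\in\{0,\dots,9\}$, and for $X=10^k$ put
\[
\mathcal{A}=\Bigl\{\sum_{i=1}^d x_i\omega_i:\ x_i=\sum_{0\le j<k}n_{i,j}10^j,\ n_{i,j}\in\{0,\dots,9\}\setminus\{a_i\}\Bigr\}.
\]
The elements of $\mathcal{A}$ have norm $O(X^d)$, and there are only about $X^{0.954d}$ of them. We wish to count the primes of $\OO$ in this thin set.

When $K=\mathbb{Q}$, Maynard \cite{May} found the order of magnitude of this count and predicted an asymptotic formula. He obtained such a formula in larger bases \cite{May,May2}. Karwatowski \cite{Kar} extended the decimal result to other bases, and Porritt \cite{Por} considered polynomials over finite fields.

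When $K=\mathbb{Q}(i)$, Pratt \cite{Pra} counted primes $x^2+y^2$ with $y$ missing some decimal digits, and Merikoski \cite{Mer} allowed $y$ to lie in a general set which is not too sparse. Both arguments need $x$ to be unrestricted. The sum of digits of Gaussian primes, which involves both coordinates but no sparse set, was studied by Drmota, Rivat and Stoll \cite{DRS} and by Morgenbesser \cite{Mor}.

We restrict all the coordinates at once, in a field of any degree. Let $\gamma_K$ be the residue of $\zeta_K$ at $1$, let $\phi_K(q)=\#(\OO/q\OO)^\times$, and let
\[
c_{\mathcal{A}}=\frac{10^d}{9^d\phi_K(10)}\,\#\Bigl\{\mathbf{n}\in\{0,\dots,9\}^d:\ n_i\ne a_i\text{ for all }i,\ \Bigl(\sum_i n_i\omega_i,10\Bigr)=1\Bigr\}.
\]

\begin{thrm}\label{thrm:Main}
For every choice of $K$, of the basis and of the digits $a_1,\dots,a_d$, we have as $k\to\infty$
\[
\#\{\pi\in\mathcal{A}:\ \pi\OO\text{ is a nonzero prime ideal}\}=\Bigl(\frac{c_{\mathcal{A}}}{d\gamma_K}+o(1)\Bigr)\frac{\#\mathcal{A}}{\log X}.
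\]
\end{thrm}

The constant $c_{\mathcal{A}}$ vanishes only if no element of $\mathcal{A}$ is coprime to $10$. It is positive, for instance, if $\omega_1=1$ and all $a_i\ge2$. The case $d=1$ is the formula predicted in \cite{May}, for $X$ a power of $10$. Our main concern is with general $d$, where units and the splitting of $2$ and $5$ cause a Diophantine difficulty which does not arise over $\mathbb{Q}$.

Taking norms gives a statement about rational primes.

\begin{thrm}\label{thrm:Norm}
The same formula holds for the number of $x\in\mathcal{A}$ such that $|\Nm_{K/\mathbb{Q}}(x)|$ is a rational prime. In particular,
\[
\#\{0\le x,y<X:\ x,y\text{ have no digit }7,\ x^2+y^2\text{ is prime}\}=\Bigl(\frac{325}{162\pi}+o(1)\Bigr)\frac{81^k}{\log X},
\]
and $x^3+2y^3+4z^3-6xyz$ represents infinitely many primes with none of $x,y,z$ containing the digit $7$.
\end{thrm}

The error term is ineffective. The only numerical inputs are two moment bounds from \cite{May}. Our method needs the $\ell^1$ exponent of the Fourier transform to be comfortably below $1/2$, and so it falls short of the hardest cases of the problem. In particular, we prove nothing about primes missing a digit in base $3$ or $4$.

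\section{Outline}

We compare $\mathcal{A}$ with the set in which only the first and last $O(\log\log X)$ digits are restricted. A simple sieve reduces this to estimating bilinear sums over products $mn$, where $m$ and $n$ lie in boxes of sides $M$ and $N$, with $MN=X$ and $X^{1/3}\le M\le N$.

The normalized Fourier transform of $\mathcal{A}$ has $\ell^1$ norm about $X^{0.35d}$. Expanding all the digits and applying Cauchy--Schwarz in $m$ leads to a term $(X^{0.7}/M)^d$, which is too large. However, if $n$ moves in a box of side $Q/M$, then the digits of $mn$ above the place $Q$ hardly change. They can be absorbed into the coefficient of $m$, at a cost of only $(X/Q)^{0.046d}$, and the troublesome term becomes $(Q^{0.7}/M)^d$. This is a sparse form of the truncation of digits used by Mauduit and Rivat \cite{MR}.

This deals with a frequency $\theta$ unless, at the resolution $1/Q$, it is close to an element of $K$ of low height. For such $\theta$ we increase $Q$ and try again. In the end we need to know that the frequencies of height at most $h$ have $\ell^1$ mass noticeably less than $h^{d/2}$.

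Such a frequency has the form $r_1+r_2+\eta$. Here the denominator of $r_1$ divides a power of $10$, that of $r_2$ is coprime to $10$, and $\eta$ has small norm. Over $\mathbb{Q}$ the term $r_1$ affects only the first few digits and $\eta$ only the last few, so the three terms can be summed separately, as in \cite[Section 10]{May}. In a field of large degree this fails. The denominator of $r_1$ may be a very high power of one prime above $2$, and $\eta$ may be large in one embedding, so both can affect every digit.

We show instead that two such frequencies which agree in their first and last digits would contradict Roth's theorem. This argument is wasteful in the denominator of $r_2$. We recover the loss by H\"older's inequality, using a fractional moment for the outer digits and the second moment for some of the middle ones.

\section{Notation}

Implied constants may depend on $K$, on the basis, and on the fixed quantities $\epsilon$ and $C$. Here $\epsilon>0$ is sufficiently small and $C$ is sufficiently large, both in terms of $K$. We take $X$ large and put
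\[
L=\log X,\qquad R=L^C,\qquad J=\lceil 2d\log_2R\rceil,\qquad H=X^{2/15}.
\]
The exponent in $L^{O(1)}$ will not depend on $C$, and the constant in $X^{O(\epsilon)}$ will not depend on $\epsilon$. We also put
\[
\lambda=\frac{27}{77}=0.350649\ldots,\qquad \kappa=\frac{\log(10/9)}{\log10}=0.045757\ldots.
\]

We write $\Nm$ for the norm and $\tau$ for the divisor function on ideals. Let $K_\mathbb{R}=K\otimes\mathbb{R}$ and $|x|=\max_\sigma|\sigma x|$, where $\sigma$ runs over the $d$ complex embeddings. Let $e(x)=\exp(2\pi i\Tr x)$, let $\OO^\vee$ be the dual of $\OO$ for the trace form, and let $\TT=K_\mathbb{R}/\OO^\vee$. We write $\|\theta\|$ for the distance from $\theta$ to $\OO^\vee$.

Cubes in $K_\mathbb{R}$ refer to the basis $\omega_i$. The coordinates $\theta_i=\Tr(\theta\omega_i)$ identify $\TT$ with $(\mathbb{R}/\mathbb{Z})^d$, and for an integer $Y$ they divide it into $Y^d$ half-open \emph{cells} of side $1/Y$. For a power of ten $Q$ we use the grid
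\[
\GG_Q=(100Q)^{-1}\OO^\vee/\OO^\vee.
\]

The denominator of $r\in K/\OO^\vee$ is the ideal $\fd(r)=\{v\in\OO:vr=0\}$. The \emph{height} of $\theta\in\TT$ at scale $Q$ is
\[
\hgt_Q(\theta)=\min_{0\ne v\in\OO}\max(|v|,\,Q\|v\theta\|).
\]
It follows at once that for $Q\le Q'$
\begin{equation}\label{eq:Height}
\hgt_Q(\theta)\le\hgt_{Q'}(\theta)\le\frac{Q'}{Q}\hgt_Q(\theta),\qquad \hgt_Q(\theta+\eta)\le(1+Q|\eta|)\hgt_Q(\theta).
\end{equation}

Let $\mathcal{B}$ be defined like $\mathcal{A}$, but with no restriction on the digits $n_{i,j}$ for $J\le j<k-J$. We put
\[
f_1=(10/9)^{dk}\mathbf{1}_{\mathcal{A}},\qquad f_0=(10/9)^{2dJ}\mathbf{1}_{\mathcal{B}},\qquad w=f_1-f_0.
\]
The letter $f$ denotes either of $f_0,f_1$. We let $\widehat f(\theta)=X^{-d}\sum_xf(x)e(-\theta x)$ and $\widehat w=\widehat f_1-\widehat f_0$. If $\mathcal{D}_{i,j}$ is the set of values which $f$ allows for $n_{i,j}$, then for powers of ten $1\le Y_1\le Y_2\le X$ we define
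\[
F_{Y_1,Y_2}(\theta)=\prod_{i=1}^d\ \prod_{Y_1\le10^j<Y_2}\Bigl|\frac{1}{\#\mathcal{D}_{i,j}}\sum_{n\in\mathcal{D}_{i,j}}\exp(2\pi\sqrt{-1}\,n10^j\theta_i)\Bigr|.
\]
This is at most $1$ and depends only on $Y_1\theta$. Moreover $F_{Y_1,Y_2}F_{Y_2,Y_3}=F_{Y_1,Y_3}$ and $|\widehat f|=F_{1,X}$.

\section{Structure of the paper}

Section \ref{sec:Basic} collects the results we quote, and two lemmas on heights. Section \ref{sec:Sieve} deduces both theorems from a Type I and a Type II estimate. Section \ref{sec:TypeI} reduces the first of these to two Fourier bounds, which are proved in Section \ref{sec:Fourier}. Section \ref{sec:TypeII} reduces the second to a minor arc estimate and a bound for frequencies of low height. These are proved in Sections \ref{sec:Minor} and \ref{sec:Low}.

\section{Basic estimates}\label{sec:Basic}

We use Mitsui's prime number theorem \cite{Mit}; see \cite{Kai} for a version for convex bodies. For any $C'>0$, any cube $\mathcal{C}\subseteq[0,X]^d$, any positive integer $q\le L^{C'}$ and any $a\in\OO$ coprime to $q$,
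\begin{equation}\label{eq:Mitsui}
\sum_{\substack{\pi\in\mathcal{C}\text{ prime}\\ \pi\equiv a\ (\mathrm{mod}\ q)}}\log|\Nm\pi|=\frac{\operatorname{vol}(\mathcal{C})}{\gamma_K\phi_K(q)}+O_{C'}\Bigl(\frac{X^d}{L^{C'}}\Bigr).
\end{equation}
Here the volume is normalized so that $\OO$ has covolume $1$.

We also use the theorem of Roth, Ridout and Lang, in the form of the subspace theorem in two variables \cite[Theorem 7.2.2]{BG}. Let $|\cdot|_\nu$ be the absolute values of $K$, normalized so that the product formula holds and $\prod_{\nu|\infty}|x|_\nu=|\Nm x|$. Let $\mathcal{S}$ be a finite set of places. For each $\nu\in\mathcal{S}$ let $\ell_\nu,\ell'_\nu$ be independent linear forms on $K^2$. Suppose that none of these forms vanishes at $(x,y)\in K^2$, and put $m_\nu=\max(|x|_\nu,|y|_\nu)$. Then for any $\delta>0$
\begin{equation}\label{eq:Roth}
\prod_{\nu\in\mathcal{S}}|\ell_\nu(x,y)\ell'_\nu(x,y)|_\nu\gg\Bigl(\prod_{\nu}m_\nu\Bigr)^{-\delta}\prod_{\nu\notin\mathcal{S}}m_\nu^{-2},
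\end{equation}
with a constant depending only on $K$, $\mathcal{S}$, $\delta$ and the forms.

The following facts are standard. A principal ideal has a generator whose conjugates are all of comparable size. A nonzero element of a fixed fractional ideal has $O(L^{d-1})$ associates of size $O(X)$. The least size of a nonzero element of a fractional ideal $\fd$ is $\asymp(\Nm\fd)^{1/d}$, and hence
\begin{equation}\label{eq:Spacing}
\|r\|\gg(\Nm\fd(r))^{-1/d}\qquad\text{for }0\ne r\in K/\OO^\vee.
\end{equation}

\begin{lmm}[Geometry of numbers]\label{lmm:Count}
For $\theta,\beta\in\TT$ and $Y,Z\ge1$ we have
\[
\#\{n\in\OO:\ |n|\le Y,\ \|n\theta+\beta\|\le1/Z\}\ll Y^d\Bigl(\frac{1}{\hgt_{YZ}(\theta)}+\frac1Y+\frac1Z\Bigr)^d.
\]
\end{lmm}

\begin{proof}
Lift $\theta$ to $K_\mathbb{R}$. Differences of solutions give points of size at most $2$ in the lattice
\[
\{(n/Y,\ Z(n\theta-c)):\ n\in\OO,\ c\in\OO^\vee\}\subseteq K_\mathbb{R}^2,
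\]
which has covolume $\asymp(Z/Y)^d$. Let $s_1\le\dots\le s_{2d}$ be its successive minima. The lattice is an $\OO$-module of rank $2$. Multiplying short vectors by the $\omega_i$ shows that $s_d\asymp s_1$ and $s_{2d}\asymp s_{d+1}$. Minkowski's second theorem then gives $s_1s_{d+1}\asymp Z/Y$, so the number of points is
\[
\ll(1+1/s_1)^d(1+1/s_{d+1})^d\ll(1+1/s_1+Y/Z)^d.
\]
Finally $s_1\gg\min(\hgt_{YZ}(\theta)/Y,\,Z)$, according as $n\ne0$ or $n=0$.
\end{proof}

\begin{lmm}[Frequencies of low height]\label{lmm:Shape}
Let $h\ge1$. If $\hgt_Q(\theta)\le h$, then $\theta=r_1+r_2+\eta$ with $r_1,r_2\in K/\OO^\vee$ and $\eta\in K_\mathbb{R}$, where $\fd(r_1)$ divides a power of $10$, $\fd(r_2)$ is coprime to $10$, and
\[
\Nm\fd(r_1)\,\Nm\fd(r_2)\prod_\sigma\max(1,Q|\sigma\eta|)\le h^d.
\]
The number of such $\theta$ in $\GG_Q$ is $O(h^{2d})$.
\end{lmm}

\begin{proof}
Write $v\theta=c+z$ with $0<|v|\le h$, $c\in\OO^\vee$ and $|z|\le h/Q$. Take $\eta=z/v$, and split $c/v$ as $r_1+r_2$ by the Chinese remainder theorem. Then $\fd(r_1)\fd(r_2)$ divides $v$, and $|\sigma v|\max(1,Q|\sigma\eta|)\le h$ for each $\sigma$. This gives the first claim.

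There are $O(h^d)$ choices of $v$. Given $v$, let $\mathfrak{g}=(v,100Q)$, so that $\Nm\mathfrak{g}\le h^d$. Multiplication by $v$ on $\GG_Q$ has a kernel of order $\Nm\mathfrak{g}$. Its image $(100Q)^{-1}\mathfrak{g}\OO^\vee/\OO^\vee$ has $O(1+h^d/\Nm\mathfrak{g})$ points within $h/Q$ of $0$. So each $v$ gives $O(h^d)$ values of $\theta$.
\end{proof}

\section{Sieve decomposition and proof of the theorems}\label{sec:Sieve}

Fix a fractional ideal $\fa$, and let $MN=X$. Let $\alpha_m$ be supported on nonzero $m\in\fa$ with $|m|\ll M$, and $\beta_n$ on nonzero $n\in\fa^{-1}$ with $|n|\ll N$. Suppose that $|\alpha_m|\le\tau(m\fa^{-1})$ and $|\beta_n|\le\tau(n\fa)$. For a function $g$ on $\OO$ we write
\[
S(g)=\sum_{m,n}\alpha_m\beta_n\,g(mn).
\]

\begin{prpstn}[Type I estimate]\label{prpstn:TypeI}
We have
\[
\sum_{\Nm\fm\le X^{d/3}}\Bigl|\sum_{x\in\fm}w(x)\Bigr|\ll X^dLR^{-1/4}.
\]
\end{prpstn}

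\begin{prpstn}[Type II estimate]\label{prpstn:TypeII}
If $X^{1/3}\le M\le X^{2/3}$, then
\[
S(w)\ll_\fa X^dL^{O(1)}R^{-1/20}.
\]
\end{prpstn}

\begin{proof}[Proof of Theorem \ref{thrm:Main} assuming Propositions \ref{prpstn:TypeI} and \ref{prpstn:TypeII}]
Choose $Z\asymp X^{d/2}$ such that $|\Nm x|\le Z^2$ on $[0,X]^d$. List the prime ideals of norm at most $Z$ as $\mathfrak{p}_1,\dots,\mathfrak{p}_I$, in order of non-decreasing norm, and let $\mathfrak{P}$ be their product. An element of $[0,X]^d$ with $|\Nm x|>Z$ is prime exactly when it is coprime to $\mathfrak{P}$. There are $O(ZL^d)$ other elements, and $w\ll X^{d\kappa}$. Hence
\[
\sum_{\pi\text{ prime}}w(\pi)=\sum_{\fd|\mathfrak{P}}\mu(\fd)\sum_{0\ne x\in\fd}w(x)+O(X^{2d/3}).
\]
The terms with $\Nm\fd\le X^{d/3}$ are covered by Proposition \ref{prpstn:TypeI}, since restoring $x=0$ costs $O(X^{2d/3})$.

For any other $\fd$, multiply together its prime factors in order of decreasing index until the norm first exceeds $X^{d/3}$. Call this product $\fm$, and write $\fd=\fm\fl$. Either $\fm$ is prime or all its prime factors have norm at most $X^{d/3}$. In both cases $X^{d/3}<\Nm\fm\le X^{2d/3}$.

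Let $j(\fm)$ be the least index occurring in $\fm$, and $j'(\fl)$ the greatest occurring in $\fl$, with $j'(\OO)=0$. The only condition linking $\fm$ and $\fl$ is $j'(\fl)<j(\fm)$. Its indicator function is
\[
\int_0^1\exp\bigl(2\pi it(j(\fm)-j'(\fl))\bigr)\sum_{b=1}^I\exp(-2\pi ibt)\,dt,
\]
and the inner sum has $L^1$ norm $O(L)$.

We now fix the ideal class of $\fm$ and a dyadic range $\Nm\fm\asymp M^d$. Then $\fm=m\fa^{-1}$, where $\fa$ is one of $O(1)$ fixed ideals and we choose one generator $m$ with all conjugates of size $\asymp M$. The elements $x\in\fm$ in the support of $w$ have the form $mn$ with $n\in\fa^{-1}$ and $|n|\ll X/M$. The condition $x\in\fm\fl$ becomes $\fl|n\fa$. Summing over $\fl$ therefore gives, for each $t$, a sum $S(w)$ as in Proposition \ref{prpstn:TypeII}. For $C$ large enough we conclude that
\begin{equation}\label{eq:Compare}
\sum_{\pi\text{ prime}}w(\pi)\ll X^dL^{-2}.
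\end{equation}

The set $\mathcal{B}$ is a union of $9^{dJ}$ cubes of side $X/10^J$, intersected with $9^{dJ}$ residue classes modulo $10^J$. The proportion of these classes which are coprime to $10$ is $c_{\mathcal{A}}\phi_K(10^J)/10^{dJ}$. Since $10^J$ is at most a fixed power of $L$, \eqref{eq:Mitsui} gives
\[
\sum_{\pi\text{ prime}}f_0(\pi)\log|\Nm\pi|=(c_{\mathcal{A}}/\gamma_K+o(1))X^d.
\]
There are $O(X^dL^de^{-\sqrt L})$ elements of $\mathcal{B}$ with $|\Nm x|\le X^de^{-\sqrt L}$, and these are negligible. For the others $\log|\Nm x|=(d+o(1))L$. By \eqref{eq:Compare} we obtain
\[
\sum_{\pi\text{ prime}}f_1(\pi)=\Bigl(\frac{c_{\mathcal{A}}}{d\gamma_K}+o(1)\Bigr)\frac{X^d}{L},
\]
which is the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:Norm}]
Prime ideals of degree at least $2$ account for $O(X^{d/2}L^d)$ elements of $\mathcal{A}$, which is negligible. For $\mathbb{Z}[i]$ we have $\gamma_K=\pi/4$ and $\phi_K(10)=32$. Exactly $6$ of these $32$ classes have a coordinate equal to $7$, so $c_{\mathcal{A}}=(100\cdot26)/(81\cdot32)=325/324$.

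The cubic form is the norm form of $\mathbb{Z}[\sqrt[3]{2}]$, and it is non-negative on non-negative arguments. Here $c_{\mathcal{A}}>0$, and each prime is represented $O(L^2)$ times.
\end{proof}

\section{Type I estimate}\label{sec:TypeI}

We follow the argument of \cite{DM} and \cite[Section 8]{May}, which rests on two lemmas.

\begin{lmm}[Moment bounds]\label{lmm:Moments}
Let $(t,\lambda_t)$ be one of
\[
(1,\lambda),\qquad(235/154,\ 59/433),\qquad(2,\kappa).
\]
Let $Y=Y_2/Y_1$, and let $\mathcal{C}$ run over the cells of side $1/Y$. Then
\[
\sum_{\mathcal{C}}\ \sup_{Y_1\theta\in\mathcal{C}}F_{Y_1,Y_2}(\theta)^t\ll Y^{d\lambda_t}.
\]
\end{lmm}

\begin{lmm}[Major arcs]\label{lmm:Major}
If $\hgt_X(\theta)\ll R$, then $\widehat w(\theta)\ll R^{-3d}$.
\end{lmm}

\begin{proof}[Proof of Proposition \ref{prpstn:TypeI} assuming Lemmas \ref{lmm:Moments} and \ref{lmm:Major}]
We detect $x\in\fm$ with the $\Nm\fm$ characters $e(rx)$ for which $\fd(r)|\fm$. The sum in the proposition is then
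\[
\ll X^d\sum_{\Nm\fm\le X^{d/3}}\frac{1}{\Nm\fm}\sum_{\fd(r)|\fm}|\widehat w(r)|\ll X^dL\sum_{\Nm\fd(r)\le X^{d/3}}\frac{|\widehat w(r)|}{\Nm\fd(r)}.
\]
There are $O(R^{2d})$ fractions with $\Nm\fd(r)\le R^d$. They have height $O(R)$, and so contribute $O(R^{-d})$ to the last sum.

Next let $D$ be a power of ten with $R\ll D\ll X^{1/3}$. The fractions with $\Nm\fd(r)\asymp D^d$ are $\gg D^{-2}$ apart, by \eqref{eq:Spacing}. Since $|\widehat f|\le F_{1,D^2}$, Lemma \ref{lmm:Moments} shows that they contribute $O(D^{d(2\lambda-1)})$. Summing over $D$ gives the result, as $1-2\lambda>1/4$.
\end{proof}

\section{Type II estimate}\label{sec:TypeII}

By symmetry we assume from now on that $X^{1/3}\le M\le X^{1/2}\le N$. We let $Q_0$ be the least power of ten with $Q_0\ge MX^{1/20}$. A trigonometric polynomial of \emph{degree} $Q$ is a function $\rho(\theta)=\sum_x\check\rho(x)e(-\theta x)$ with $\check\rho$ supported on $\OO\cap[-Q,Q]^d$.

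\begin{prpstn}[Mass of low frequencies]\label{prpstn:Low}
Let $Q\le X$ be a power of ten and let $1\le h\le Q^{1/5}$. Then
\[
\sum_{\substack{\theta\in\GG_Q\\ \hgt_Q(\theta)\le h}}F_{1,Q}(\theta)\ll h^{0.44d}.
\]
\end{prpstn}

\begin{prpstn}[Minor arcs]\label{prpstn:Minor}
Let $Q\in[Q_0,X]$ be a power of ten. Let $\Theta$ be the set of $\theta\in\GG_Q$ with $\hgt_Q(\theta)\ge HX^{-\epsilon}$ and, if $Q>Q_0$, also with $\hgt_Q(\theta)\le HX^{2\epsilon}$. Let $\rho$ have degree $Q$, and suppose that $|\rho|\le1$ and that $\rho\ll X^{-10d}$ on $\GG_Q\setminus\Theta$. Then
\[
S(f*\check\rho)\ll X^{d-\epsilon}.
\]
\end{prpstn}

Here and in Section \ref{sec:Minor} we use the following remark. Let $\Psi\ge0$ be a Schwartz function with compactly supported Fourier transform, such that $\Psi(m/M)\ge1$ on the support of $\alpha$. Fix a positive integer $b$ with $b\fa^{-1}\subseteq\OO$. The dual of $\fa$ is $\fa^{-1}\OO^\vee\subseteq b^{-1}\OO^\vee$, so Poisson summation gives, for $z\in K_\mathbb{R}$,
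\begin{equation}\label{eq:Poisson}
\sum_{m\in\fa}\Psi(m/M)e(mz)\ll M^d\,\mathbf{1}_{\|bz\|\ll1/M}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prpstn:TypeII} assuming Propositions \ref{prpstn:Low} and \ref{prpstn:Minor}]
Fix a smooth function $\Phi$ supported on $[-1,1]^d$, with $\Phi(0)=1$ and with non-negative Fourier transform. The kernel $\sum_{x\in\OO}\Phi(x/Q)e(-\theta x)$ is non-negative and has mean $1$. It is $O_{C'}(Q^d(1+Q\|\theta\|)^{-C'})$ for every $C'$.

Let $\chi_Q$ be the convolution of this kernel with the indicator function of $\{\theta:\hgt_Q(\theta)\le H\}$. Then $\chi_Q$ has degree $Q$ and takes values in $[0,1]$. By \eqref{eq:Height}, it is $1+O(X^{-10d})$ when $\hgt_Q(\theta)\le HX^{-\epsilon}$, and it is $O(X^{-10d})$ when $\hgt_Q(\theta)\ge HX^{\epsilon}$. We write
\[
1=(1-\chi_{Q_0})+\sum_{Q_0<Q\le X}(\chi_{Q/10}-\chi_Q)+\chi_X,
\]
where $Q$ runs over powers of ten. Proposition \ref{prpstn:Minor} applies to every term but the last, for both $f_0$ and $f_1$. Thus
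\[
S(w)=S(w*\check\chi_X)+O(X^{d-\epsilon}L).
\]

The function $w*\check\chi_X$ is supported on $[-X,2X]^d$. Let $\psi$ be smooth, equal to $1$ on $[-1,2]^d$ and supported on $[-2,3]^d$. Fourier expansion modulo $100X$ gives
\begin{equation}\label{eq:Final}
w*\check\chi_X(x)=100^{-d}\sum_{\theta\in\GG_X}\chi_X(\theta)\widehat w(\theta)\,\psi(x/X)e(\theta x).
\end{equation}
We have $\sum|\alpha_m|^2\sum|\beta_n|^2\ll X^dL^{O(1)}$. By Cauchy--Schwarz, \eqref{eq:Poisson} and Lemma \ref{lmm:Count}, for any $\theta$
\begin{align*}
\Bigl|\sum_{m,n}\alpha_m\beta_ne(\theta mn)\Bigr|^2&\ll M^d\sum_m|\alpha_m|^2\sum_{\substack{n,n'\\ \|b(n-n')\theta\|\ll1/M}}|\beta_n\beta_{n'}|\\
&\ll\frac{X^{2d}L^{O(1)}}{\min(\hgt_X(\theta),M)^{d}}.
\end{align*}
We expand $\psi$ as a Fourier integral. This shifts $\theta$ by $t/X$, with a weight decaying rapidly in $t$, and by \eqref{eq:Height} the height changes by a factor of at most $1+|t|$. So for $\hgt_X(\theta)\le HX^\epsilon$,
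\[
\sum_{m,n}\alpha_m\beta_n\psi(mn/X)e(\theta mn)\ll X^dL^{O(1)}\hgt_X(\theta)^{-d/2}.
\]

We insert this in \eqref{eq:Final}, where larger heights are negligible. For heights at most $R$ we use Lemmas \ref{lmm:Shape} and \ref{lmm:Major}. For heights in a dyadic range $(h/2,h]$ above $R$ we use Proposition \ref{prpstn:Low}. This gives
\[
S(w*\check\chi_X)\ll X^dL^{O(1)}\Bigl(R^{-d}+\sum_{h=2^j\ge R}h^{-0.06d}\Bigr)\ll X^dL^{O(1)}R^{-1/20}.\qedhere
\]
\end{proof}

\section{Fourier estimates}\label{sec:Fourier}

\begin{proof}[Proof of Lemma \ref{lmm:Moments}]
The sum factors over the coordinates, so we may take $d=1$. A cell of side $1/YY'$ containing $\theta$ corresponds bijectively to a pair consisting of the cell of side $1/Y$ containing $\theta$ and the cell of side $1/Y'$ containing $Y\theta$. Hence the bounds for adjacent blocks of digits multiply. It is therefore enough to treat a block in which the digits are all free or all restricted.

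A free block gives a function which is $O(\min(1,1/Y\|\theta\|))$, and so a sum which is $O(\log2Y)$.

For a restricted block, write $P_Y$ for the normalized exponential sum. Then
\[
\sum_{0\le a<Y}|P_Y(a/Y)|^t\ll Y^{\lambda_t}.
\]
For $t=2$ this is Parseval's identity. For $t=1$ and $t=235/154$ it is \cite[Lemma 10.2]{May}, with the eigenvalue bounds in the proofs of \cite[Lemmas 10.3 and 10.4]{May}.

Now $P_{10Y}(a/10Y)=P_Y(a/10Y)P_{10}(a/10)$, and $|P_{10}(a/10)|\ge1/9$. So the same bound holds for $P_Y$ on the finer grid of points $a/10Y$. Since the frequencies of $P_Y$ lie in $[0,Y)$, interpolation with a de la Vall\'ee Poussin kernel gives
\[
|P_Y(\theta)|\ll\sum_{0\le a<10Y}\frac{|P_Y(a/10Y)|}{(1+Y\|\theta-a/10Y\|)^2}.
\]
We apply H\"older's inequality and sum over the cells.
\end{proof}

The correspondence between cells used above also shows that, for powers of ten $Y\le Q\le X$,
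\begin{equation}\label{eq:Mixed}
\sum_{\theta\in\GG_Q}F_{1,Y}(\theta)F_{Y,Q}(\theta)^2\ll Y^{d\lambda}(Q/Y)^{d\kappa}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lmm:Major}]
The transforms $\widehat f_0$ and $\widehat f_1$ differ only in the factor coming from the places $J\le j<k-J$. In each case this factor is an average of $e(-\theta y)$ over some $y\in10^J\OO$ with $|y|\ll10^{-J}X$.

Write $\theta=r_1+r_2+\eta$ as in Lemma \ref{lmm:Shape}. Both denominators have norm $O(R^d)$, and $|\eta|\ll R^d/X$. Our choice of $J$ ensures that $10^Jr_1=0$. If $r_2=0$, then both factors are $1+O(R^d10^{-J})=1+O(R^{-3d})$.

Otherwise some coordinate of $r_2$, say the $i$th, has a denominator $q$ coprime to $10$ with $1<q\ll R^d$. For $J\le j\le k/2$, the number $10^j\theta_i$ is then at distance at least $1/2q$ from $\mathbb{Z}$. While this distance is below $1/20$, it is multiplied by $10$ at each step. It is therefore at least $1/20$ for $\gg L/\log R$ values of $j$. Each set $\mathcal{D}_{i,j}$ contains two consecutive digits, so each such $j$ contributes a factor bounded away from $1$. Thus both transforms are $O(\exp(-cL/\log R))$ for some $c>0$.
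\end{proof}

\section{Minor arcs}\label{sec:Minor}

We keep the notation of Proposition \ref{prpstn:Minor}, and put $F=F_{1,Q}$ and $V=Q/M$, so that $X^{1/20}\le V\le N$. For $\theta,\theta'\in\Theta$ let
\[
P(\theta,\theta')=\frac{\#\{n,v\in\OO:\ |n|\ll N,\ |v|\ll V,\ \|(\theta-\theta')n-\theta'v\|\ll1/M\}}{(NV)^d},
\]
with suitably large implied constants.

\begin{lmm}[Removing the leading digits]\label{lmm:Remove}
We have
\[
\frac{|S(f*\check\rho)|^2}{X^{2d}}\ll X^{O(\epsilon)}\Bigl(\frac XQ\Bigr)^{d\kappa}\sum_{\theta,\theta'\in\Theta}F(\theta)F(\theta')P(\theta,\theta')+X^{-d}.
\]
\end{lmm}

\begin{proof}
Separating the digits at the place $Q$, we write
\[
f(x)=\sum_{c\in\OO}u(c)f'(x-Qc).
\]
Here $f'$ is supported on $[0,Q)^d$ and has sum $Q^d$, while $0\le u\le(X/Q)^{d\kappa}$ and $\sum_cu(c)=(X/Q)^d$. Then $f*\check\rho(x)=\sum_cu(c)g(x-Qc)$, where $g=f'*\check\rho$ is supported on $[-Q,2Q]^d$.

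It is enough to consider the terms with $c$ in one class $c_0$ modulo $100$. For these we define the periodic function
\[
G(x)=\sum_{c\equiv c_0}g(x-Qc)=\sum_{\theta\in\GG_Q}G_\theta\,e(\theta x),\qquad|G_\theta|\le|\rho(\theta)|F(\theta).
\]

Cover the range of $n$ by disjoint cubes $\mathcal{N}$ of side $\asymp V$, so small that $m\mathcal{N}$ always lies in a cube of side $Q$. Given $m$ and $\mathcal{N}$, there is at most one $c\equiv c_0$ for which $m\mathcal{N}$ meets $Qc+[-Q,2Q]^d$. Put $u(m,\mathcal{N})=u(c)$ for this $c$, and $u(m,\mathcal{N})=0$ if there is none. The sum to be estimated is exactly
\begin{equation}\label{eq:Cells}
\sum_{m,\mathcal{N}}\alpha_mu(m,\mathcal{N})\sum_{n\in\mathcal{N}}\beta_nG(mn).
\end{equation}

Each cube $\mathcal{N}$ contains $\asymp V^d$ nonzero points of $\fa^{-1}$. Each $x\ne0$ arises as $mn$ in $O(X^\epsilon)$ ways. Hence
\[
V^d\sum_{m\ne0,\,\mathcal{N}}u(m,\mathcal{N})\ll X^\epsilon\sum_cu(c)\,\#\{x\in\OO:|x-Qc|\ll Q\}\ll X^{d+\epsilon},
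\]
and so
\[
\sum_{m,\mathcal{N}}|\alpha_mu(m,\mathcal{N})|^2\ll X^{O(\epsilon)}(X/V)^d(X/Q)^{d\kappa}.
\]

We apply Cauchy--Schwarz to \eqref{eq:Cells}. By \eqref{eq:Poisson}, the other factor is at most
\[
\sum_{m\in\fa}\Psi\Bigl(\frac mM\Bigr)\sum_{\mathcal{N}}\Bigl|\sum_{n\in\mathcal{N}}\beta_nG(mn)\Bigr|^2\ll X^{O(\epsilon)}M^d\sum_{\theta,\theta'}|G_\theta G_{\theta'}|\sum_{\mathcal{N}}\sum_{\substack{n,n'\in\mathcal{N}\cap\fa^{-1}\\ \|\theta bn-\theta'bn'\|\ll1/M}}1.
\]
Frequencies outside $\Theta$ make a negligible contribution. For the others, we take $bn$ and $b(n'-n)$ as new variables. The count over $\mathcal{N},n,n'$ is then at most $(NV)^dP(\theta,\theta')$, and the lemma follows.
\end{proof}

\begin{lmm}[Pairs of frequencies]\label{lmm:Pairs}
If $Q\le X^{0.68}$, then
\[
\sum_{\theta,\theta'\in\Theta}F(\theta)F(\theta')P(\theta,\theta')\ll\Bigl(\frac QX+\frac1M\Bigr)^d\Bigl(\sum_{\theta\in\Theta}F(\theta)\Bigr)^2+X^{O(\epsilon)}\Bigl(\frac{Q^\kappa}{H^{1-2\lambda+\kappa}}+\frac{Q^\kappa}{V}\Bigr)^d.
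\]
\end{lmm}

\begin{proof}
Let $\xi=\theta-\theta'$ have denominator $\mathfrak{e}$, and put $E=(\Nm\mathfrak{e})^{1/d}$ and $H_0=HX^{-\epsilon}$. For $v\in\OO$ we have either $v\in\mathfrak{e}$ or $\|v\xi\|\gg1/Q$. Thus $\hgt_X(\xi)\gg\min(E,X/Q)$. By Lemma \ref{lmm:Count}, for each $v$ the proportion of $n$ counted by $P(\theta,\theta')$ is
\[
\ll(1/E+Q/X+1/M)^d.
\]

Suppose that $E\le H_0$, so that this proportion is $O(E^{-d})$. We then also restrict $v$. Choose $0\ne v_0\in\mathfrak{e}$ with $|v_0|\ll E$. Multiplying by $v_0$ shows that any $v$ counted satisfies $\|v_0\theta'v\|\ll E/M$. From the definition of the height,
\[
\hgt_{Q/E}(v_0\theta')\gg\hgt_Q(\theta')/E\ge H_0/E.
\]
By Lemma \ref{lmm:Count} again, the proportion of such $v$ is $O((E/H_0+1/V)^d)$. So for every $E$ we have
\begin{equation}\label{eq:P}
P(\theta,\theta')\ll\Bigl(\frac QX+\frac1M\Bigr)^d+\Bigl(\frac1{\max(E,H_0)}+\frac1{EV}\Bigr)^d.
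\end{equation}

The first term of \eqref{eq:P} gives the first term of the lemma. For the second we fix $\mathfrak{e}$, which divides $100Q$ and so takes $L^{O(1)}$ values. Choose a power of ten $Y\le Q$ with $Y\asymp E$. Let $\mathcal{K}$ run over the cosets of $\mathfrak{e}^{-1}\OO^\vee/\OO^\vee$ in $\GG_Q$. The points of a coset are $\gg1/Y$ apart, by \eqref{eq:Spacing}. Cauchy--Schwarz, Lemma \ref{lmm:Moments} and \eqref{eq:Mixed} now give
\begin{align*}
\sum_{\mathcal{K}}\Bigl(\sum_{\theta\in\mathcal{K}}F(\theta)\Bigr)^2&\le\sum_{\mathcal{K}}\Bigl(\sum_{\theta\in\mathcal{K}}F_{1,Y}(\theta)\Bigr)\Bigl(\sum_{\theta\in\mathcal{K}}F_{1,Y}(\theta)F_{Y,Q}(\theta)^2\Bigr)\\
&\ll(E^{2\lambda-\kappa}Q^\kappa)^d.
\end{align*}
We multiply this by the second term of \eqref{eq:P}. Since $0<2\lambda-\kappa<1$, the two resulting expressions are largest at $E=H_0$ and at $E=1$ respectively.
\end{proof}

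\begin{proof}[Proof of Proposition \ref{prpstn:Minor} assuming Proposition \ref{prpstn:Low}]
We show that each term in the bound of Lemma \ref{lmm:Remove} is at most $X^{ds+O(\epsilon)}$, for an exponent $s<-10^{-4}$.

Suppose first that $Q\le X^{0.68}$, and apply Lemma \ref{lmm:Pairs}. Its last two terms give the exponents
\[
\kappa-\frac2{15}(1-2\lambda+\kappa)<0.04576-0.04592\qquad\text{and}\qquad\kappa-\frac1{20}<-0.004.
\]
For its first term there are two cases.

If $Q=Q_0$, write $M=X^\mu$ and use $\sum_\Theta F\ll Q^{d\lambda}$. The exponent is
\[
\kappa(0.95-\mu)+2\lambda(\mu+0.05)+\max(\mu-0.95,\,-\mu).
\]
This is convex in $\mu$, and it is less than $-0.03$ at $\mu=1/3$ and at $\mu=1/2$.

If $Q>Q_0$, then $\#\Theta\ll X^{O(\epsilon)}H^{2d}$ by Lemma \ref{lmm:Shape}. Cauchy--Schwarz and Lemma \ref{lmm:Moments} give $(\sum_\Theta F)^2\ll X^{O(\epsilon)}H^{2d}Q^{d\kappa}$. The exponent is at most $4/15+\kappa-0.32<-0.007$.

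Now suppose that $Q>X^{0.68}$. Then $Q>Q_0$, and both $V$ and $M$ exceed $H$. Lemma \ref{lmm:Count}, applied to $v$ for each fixed $n$, shows that $P(\theta,\theta')\ll X^{O(\epsilon)}H^{-d}$. Since $H^5=X^{2/3}$, Proposition \ref{prpstn:Low} gives $\sum_\Theta F\ll X^{O(\epsilon)}H^{0.44d}$. The exponent is at most
\[
0.32\kappa-0.12\cdot\frac2{15}<-0.001.\qedhere
\]
\end{proof}

\section{Frequencies of low height}\label{sec:Low}

It remains to prove Proposition \ref{prpstn:Low}. By Lemma \ref{lmm:Shape} we may assume that $h$ is large.

We sort the frequencies into families. A family $\mathcal{F}$ is specified by an ideal $\fd_1$ dividing a power of $10$, and by powers of two $D\ge1$ and $T_\sigma=T_{\bar\sigma}\ge1$. It consists of those $\theta\in\GG_Q$ which can be written as $r_1+r_2+\eta$ with
\[
\fd(r_1)=\fd_1,\qquad(\fd(r_2),10)=1,\qquad\Nm\fd(r_2)\le D^d,\qquad|\sigma\eta|\le T_\sigma/Q\ \text{ for all }\sigma.
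\]
Put $E=(\Nm\fd_1)^{1/d}$ and $U=(\prod_\sigma T_\sigma)^{1/d}$. By Lemma \ref{lmm:Shape}, the frequencies of height at most $h$ are covered by $(\log h)^{O(1)}$ families, each satisfying
\begin{equation}\label{eq:EUD}
EUD\ll h.
\end{equation}
We fix such a family. Let $Y$, $A$ and $B$ be the least powers of ten with
\[
Y\ge D^2,\qquad A\ge ED^4h^\epsilon,\qquad B\ge Uh^\epsilon.
\]

\begin{lmm}[Middle digits]\label{lmm:Middle}
If $W$ is a power of ten with $WY\le Q$, then
\[
\sum_{\theta\in\mathcal{F}}F_{W,WY}(\theta)^2\ll(EUD^{2\kappa})^d.
\]
\end{lmm}

\begin{proof}
There are at most $E^d$ choices of $r_1$. Since all $T_\sigma\ge1$, the range of $\eta$ is covered by $O(U^d)$ cubes of side $1/Q$. Fix $r_1$ and one such cube. Each $r_2$ then gives $O(1)$ frequencies $\theta$, and these satisfy $W\theta=Wr_2+\beta+O(1/Y)$ for a fixed $\beta$.

The points $Wr_2$ are distinct, because the denominators are coprime to $10$. By \eqref{eq:Spacing} they are $\gg1/Y$ apart. So each cell of side $1/Y$ contains $O(1)$ of the points $W\theta$, and Lemma \ref{lmm:Moments} gives the result.
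\end{proof}

\begin{lmm}[Outer digits]\label{lmm:Outer}
Suppose that $\theta,\theta'\in\mathcal{F}$ lie in the same cell of side $1/A$, and that $(Q/B)\theta=(Q/B)\theta'$. Then $\theta=\theta'$.
\end{lmm}

\begin{proof}
Suppose not. Then $\theta-\theta'$ lifts to a nonzero $\xi\in(B/Q)\OO^\vee$ with $|\xi|\ll1/A$. Subtracting the two representations gives $\xi=r+\eta$, where $r,\eta\in K$ and $|\sigma\eta|\le2T_\sigma/Q$ for all $\sigma$. The denominator of $r$ divides $\fd_1\fd_2$, for some $\fd_2$ coprime to $10$ with $\Nm\fd_2\le D^{2d}$.

We have $|\Nm\xi|\gg(B/Q)^d$ and $|\Nm\eta|\ll(U/Q)^d$. Hence $\xi\ne\eta$, that is, $r\ne0$. It follows that $|r|\gg1/(ED^2)$, which is much larger than $|\xi|$. Therefore
\[
h^{-2}\ll\frac1{ED^2}\ll|\eta|\ll\frac{h^d}{Q}.
\]
In particular $\eta\ne0$ and $Q\ll h^{d+2}$.

We apply \eqref{eq:Roth} to the point $(\xi,r)$, with $\mathcal{S}$ consisting of the infinite places and the places dividing $10$. At the infinite places we take the forms $\xi$ and $\xi-r=\eta$. At the places dividing $10$ we take the forms $\xi$ and $r$. We have just seen that none of these vanishes. Moreover
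\[
\prod_{\nu|\infty}|\xi\eta|_\nu\ll\Bigl(\frac{U}{AQ}\Bigr)^d,\qquad\prod_{\nu|10}|\xi r|_\nu\ll\Bigl(\frac{QE}{B}\Bigr)^d,\qquad\prod_{\nu\notin\mathcal{S}}m_\nu\ll D^{2d}.
\]
Since $Q\ll h^{d+2}$, we also have $\prod_\nu m_\nu\le h^{O(1)}$. Taking $\delta$ small enough in \eqref{eq:Roth} gives
\[
\Bigl(\frac{EU}{AB}\Bigr)^d\gg h^{-\epsilon}D^{-4d}.
\]
This contradicts $AB\ge EUD^4h^{2\epsilon}$ when $h$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Low}]
It suffices to show that each family contributes $O(h^{0.435d})$.

Suppose first that $D>(EU)^2$, so that $EU\ll h^{1/3}$ by \eqref{eq:EUD}. Since $Y^2\ll h^4$, we have $Y^2\le Q$, and so
\[
F_{1,Q}\le F_{1,Y}F_{Y,Y^2}\le F_{1,Y}^2+F_{Y,Y^2}^2.
\]
By Lemma \ref{lmm:Middle}, the family contributes
\[
\ll(EUD^{2\kappa})^d\ll h^{d(2\kappa+(1-2\kappa)/3)}\ll h^{0.4d}.
\]

Now suppose that $D\le(EU)^2$, so that $D\ll h^{2/3}$. Then
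\[
AYB\ll EUD^6h^{2\epsilon}\ll h^{13/3+2\epsilon}.
\]
Thus $AYB\le Q$, and so $F_{1,Q}\le F_{1,A}F_{A,AY}F_{Q/B,Q}$.

Let $t=235/154$. The point $(Q/B)\theta$ lies in $\GG_B$, which has $O(1)$ points in each cell of side $1/B$. By Lemma \ref{lmm:Outer}, only $O(1)$ frequencies $\theta\in\mathcal{F}$ lie in a given cell of side $1/A$ and have $(Q/B)\theta$ in a given cell of side $1/B$. Lemma \ref{lmm:Moments} therefore gives
\[
\sum_{\theta\in\mathcal{F}}\bigl(F_{1,A}(\theta)F_{Q/B,Q}(\theta)\bigr)^t\ll(AB)^{59d/433}.
\]
The exponent conjugate to $t$ is $235/81>2$. By H\"older's inequality and Lemma \ref{lmm:Middle},
\begin{align*}
\sum_{\theta\in\mathcal{F}}F_{1,Q}(\theta)&\ll\Bigl((EUD^4h^{2\epsilon})^{\frac{59}{433}\cdot\frac{154}{235}}\,(EUD^{2\kappa})^{\frac{81}{235}}\Bigr)^d\\
&\ll\bigl((EU)^{0.434}D^{0.389}h^\epsilon\bigr)^d\ll h^{0.435d}.
\end{align*}
This proves Proposition \ref{prpstn:Low}, and with it Theorems \ref{thrm:Main} and \ref{thrm:Norm}.
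\end{proof}

\end{document}
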